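# R-matrices and qKZ equations for arbitrary quivers with potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the correspondence between quantum integrable systems and quasimap counts to the critical cohomology of arbitrary framed quiver varieties with potentials. The quiver need not be symmetric and the shift need not be antidominant. In this generality Hall envelopes violate the Yang–Baxter equation. We show that the equation is restored when R-matrices are allowed to have entries in the cohomological Hall algebra. We identify the shift operators with the resulting qKZ operators, and the transfer matrices with quantum multiplication by $q$-characters. This answers, in cohomology, a question of Cao, Okounkov, Zhou and Zhou about shifts that are not antidominant.

## 1. Introduction

### 1.1. Overview

Curve counting in a Nakajima variety is governed by a solution of the Yang–Baxter equation [MO, Oko]. Stable envelopes produce R-matrices, the shift operators are the corresponding quantum Knizhnik–Zamolodchikov (qKZ) operators, and quantum multiplication is described by transfer matrices, as Nekrasov and Shatashvili predicted [NS].

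Cao, Okounkov, Zhou and Zhou [COZZ, COZZ1] carried this theory over to critical loci under two hypotheses: the quiver is symmetric, and the shift $\mu=\mathbf d_{\rm out}-\mathbf d_{\rm in}$ is antidominant. They show by a $K$-theoretic example that the Yang–Baxter equation fails for a dominant shift [COZZ, Prop. 9.26]. They pose the problem of finding what relates representation theory to enumerative geometry for such shifts, and [COZZ1, §1.1] also asks about other stability conditions. For nonsymmetric quivers, Galakhov, Li and Yamazaki [GLY] found obstructions to the Yang–Baxter equation and hence to the Bethe/gauge correspondence.

The difficulty cannot be removed by a better choice of envelopes. In Example 5.4, the shift operators are not the qKZ operators of any R-matrix with scalar entries on the cohomology of the variety.

Our solution is to change the ring of scalars. The sites of the spin chain become bimodules over the Hall algebra, and tensor products are taken over that algebra. Both hypotheses can then be dropped.

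### 1.2. Hall bimodules and R-matrices

Let $Q$ be any finite quiver with a potential invariant under a torus $\mathsf T$, and let $\mathbb K=\operatorname{Frac}H_{\mathsf T}(\mathrm{pt})$. We make the usual assumption that potentials have no nonzero critical values. For a framing $\mathbf d$, the quiver variety $X=\mathcal M_\theta(\mathbf v,\mathbf d)$ is open in the stack $\mathfrak M(\mathbf v,\mathbf d)$ of all framed representations. Put
$$M^{\mathbf d}=\bigoplus_{\mathbf v}H^{\mathsf T}(\mathfrak M(\mathbf v,\mathbf d),\mathsf w)\otimes\mathbb K .$$
The zero framing gives the cohomological Hall algebra $\mathcal H$, and every $M^{\mathbf d}$ is an $\mathcal H$-bimodule. If the potential does not involve the framing, this bimodule is $\mathcal H$ itself, with the left and right multiplications twisted by the Euler classes of the incoming and outgoing framings.

**Theorem 1.1** (Theorems 3.2, 3.4). *Let $\mathbf d_1,\dots,\mathbf d_n$ be framings of arbitrary shifts with independent spectral parameters. The Hall product is an isomorphism*
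$$M^{\mathbf d_1}\otimes_{\mathcal H}\cdots\otimes_{\mathcal H}M^{\mathbf d_n}\xrightarrow{\ \sim\ }M^{\mathbf d_1+\dots+\mathbf d_n}.$$
*The resulting bimodule isomorphisms $\check R_{kl}\colon M^{\mathbf d_k}\otimes_{\mathcal H}M^{\mathbf d_l}\to M^{\mathbf d_l}\otimes_{\mathcal H}M^{\mathbf d_k}$ satisfy unitarity and the Yang–Baxter equation.*

Each $M^{\mathbf d}$ is free as a left $\mathcal H$-module, on the critical cohomology of the quiver varieties. So $\check R$ is a matrix of the usual size with entries in $\mathcal H$, and it solves a dynamical Yang–Baxter equation with noncommutative base $\mathcal H$. Hall envelopes retain only the constant terms of these entries.

### 1.3. Quantum critical cohomology

Closing the spin chain into a circle means taking a trace of the bimodule. Let $z$ be the Kähler variables and $\epsilon$ the weight of the rotation of $\mathbb P^1$. Let $\tau$ be the automorphism of $\mathcal H[\epsilon]$ that adds $\epsilon$ to all Chern roots. We define
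$$\operatorname{Tr}(M)=M[\epsilon][\![z]\!]\Big/\big(a\star m-z^{\dim a}\,m\star\tau(a)\big),\qquad a\in\mathcal H,\ m\in M .$$
The stability condition enters only through the completion in $z$.

**Theorem 1.2** (Theorem 4.3, Corollary 4.4). *For every framing and every generic stability condition, the capped descendent vertex is an isomorphism*
$$\mathsf{Cap}\colon \operatorname{Tr}(M^{\mathbf d})_{\mathbf v}\xrightarrow{\ \sim\ }H^{\mathsf T}(X,\mathsf w)_{\mathbb K}[\epsilon][\![z]\!].$$
*It carries $\epsilon z_i\partial_{z_i}+c_1(\mathcal V_i)$ to the quasimap quantum connection. The map $\mathsf{Cap}$ and all two-point genus zero quasimap operators are determined by an explicit recursion in the bimodule.*

### 1.4. Quantum Knizhnik–Zamolodchikov equations

The $k$-th qKZ operator carries the $k$-th site once around the circle.

**Theorem 1.3** (Theorem 4.5). *Let $\mathbf d=\mathbf d_1+\dots+\mathbf d_n$. For every generic stability condition, $\mathsf{Cap}$ identifies the qKZ operators of the R-matrices $\check R_{kl}$ with the quasimap shift operators of the framing torus.*

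The proof in the symplectic case [Oko] uses degree bounds and rigidity, which are not available here. We use instead a Hecke modification of quasimaps at the descendent point. It reverses the order of a Hall product, and gives both the relations of $\operatorname{Tr}$ and the qKZ operators.

### 1.5. Transfer matrices

An auxiliary framing $\mathbf a$ with spectral parameter $u$ defines a transfer matrix $T_{\mathbf a}(u)$ on $M^{\mathbf d}$, as a partial trace of $\check R$.

**Theorem 1.4** (Theorem 5.2, Corollary 5.3). *For the cyclic stability condition and $\epsilon=0$, the map $\mathsf{Cap}$ intertwines $T_{\mathbf a}(u)$ with quantum multiplication by the $q$-character of $\mathbf a$. The eigenvalues of quantum multiplication by tautological classes are algebraic functions of $z$, and they are given by solutions of the Bethe equations.*

For symmetric quivers with antidominant framings, our R-matrices reduce to those of [COZZ] (Proposition 6.1). For symmetric quivers with an arbitrary shift, the RTT algebra of the ordinary stable envelope R-matrices acts on $M^{\mathbf d}$ (Proposition 6.2). In that case the answer to the problem above is as follows. The quantum group acts on the critical cohomology of the stack, and quantum cohomology is a quotient of this module over the Baxter subalgebra.

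### Related works and future directions

The Hall algebra is due to Kontsevich and Soibelman [KS]. Hall products of framed representations were related to stable envelopes in [Bot, COZZ]. Gaiotto, Grygoryev and Li [GGL] proposed Hall algebra bimodules of framed quivers, and their tensor products, as a model for line defects; see also [LO]. Dynamical Yang–Baxter equations over a noncommutative base were introduced in [Xu, DoM]. In finite type, R-matrices for certain modules of arbitrary shift were constructed in [HZ].

The closest precursor of $\operatorname{Tr}$ is the work of Feigin, Jimbo, Miwa and Mukhin [FJMM]. They obtain the Bethe ansatz for quantum toroidal $\mathfrak{gl}_1$ from the quotient of a shuffle bimodule by twisted commutators. The version with $\epsilon\ne0$ is in the spirit of [TV, AO]. Relations among descendents were described through Coulomb branches in [Zho, DKK], and Hecke modifications of quasimaps are studied in [BDGHK, BT]. González [Gon] proves the compatibility of the quantum Kirwan map with the shift operators of central and flavour cocharacters. For quantum affine algebras, the $q$-character formula for transfer matrices is the conjecture of [FR], proved in [FH]. Its quasimap meaning was found in [PSZ].

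We treat only cohomology, and only after equivariant localization. Our enumerative operators are defined by letting virtual classes of the smooth variety $X$ act as correspondences, as in [COZZ1]. We do not compare them with the theory with $R$-charges of [CZ]. The $K$-theoretic version remains open, as does a presentation of the algebra generated by the R-matrices of a nonsymmetric quiver.

## 2. Critical cohomology and Hall bimodules

In this section we fix conventions and recall the Harder–Narasimhan decomposition in the form we need.

### 2.1. Correspondences

Cohomology is $\mathsf T$-equivariant, has rational coefficients, and is tensored with $\mathbb K$. For a smooth quotient stack $Y$ with an invariant function $\mathsf w$, write $H(Y,\mathsf w)=H(Y,\varphi_{\mathsf w}\mathbb Q)$, with $\varphi$ normalized as in [COZZ, §2.2]. This is a module over ordinary cohomology. It has pullbacks and proper pushforwards, which satisfy the projection formula. For a closed embedding of smooth stacks, $i^*i_*$ is multiplication by the Euler class of the normal bundle. Pullback along an affine fibration is an isomorphism.

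If $0$ is the only critical value of $\mathsf w$ and of $\mathsf w'$, the Thom–Sebastiani and Künneth theorems give
$$H(Y,\mathsf w)\otimes_{\mathbb K}H(Y',\mathsf w')\cong H(Y\times Y',\mathsf w\boxplus\mathsf w').$$
We regard these groups as super vector spaces, by cohomological degree. *All permutations of factors and all traces include the Koszul signs, which we do not write.*

Let $Y$ be a variety and let $F$ run over the fixed components of a subtorus. Multiplying the localization formula for $1\in H(Y)$ by a class $m\in H(Y,\mathsf w)$ gives
$$m=\sum_F i_{F*}\frac{i_F^*m}{e(N_F)}.\tag{2.1}$$
In particular, restriction to the fixed locus is an isomorphism.

A *correspondence* from $(Y_0,\mathsf w_0)$ to $(Y_1,\mathsf w_1)$ consists of a possibly singular stack $Z$, a map $f\colon Z\to Y_0$, a proper map $g\colon Z\to Y_1$ with $\mathsf w_0f=\mathsf w_1g$, and a Borel–Moore class $c\colon\mathbb Q_Z\to\omega_Z$. We omit even degree shifts. The correspondence acts by
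$$H(Y_0,\varphi\mathbb Q)\xrightarrow{f^*}H(Z,\varphi\mathbb Q)\xrightarrow{\varphi(c)}H(Z,\varphi\,\omega_Z)\xrightarrow{g_*}H(Y_1,\varphi\,\omega_{Y_1})=H(Y_1,\mathsf w_1),$$
and we write this operator as $g_*(f^*(-)\cap c)$.

**Lemma 2.1.** *The composition of the operators of $(Z_1,f_1,g_1,c_1)$ and $(Z_2,f_2,g_2,c_2)$ is the operator of $Z_1\times_{Y_1}Z_2$, equipped with the refined intersection product of $c_1$ and $c_2$.*

*Proof.* Since $Y_1$ is smooth, $c_1$ is the same as a morphism $\kappa\colon g_{1*}\mathbb Q\to\mathbb Q_{Y_1}$. Vanishing cycles commute with proper pushforward, and $g_{1*}(-\cap c_1)$ is induced by $\varphi(\kappa)$. By proper base change, $c_2\circ f_2^*\kappa$ is a Borel–Moore class on the fibre product, and this class is the refined product. The lemma follows from the naturality of $f_2^*\varphi\to\varphi f_2^*$, applied to $\kappa$. ∎

It is enough for $g$ to be proper on the fixed locus $Z'$ of a subtorus. Indeed, a nonzero equivariant scalar acts by zero on the dualizing complex of $Z\setminus Z'$. So pushforward from $Z'$ is an isomorphism on $H(-,\varphi\,\omega)$, and we use it to define $g_*$.

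### 2.2. Framed quivers

**Setting 2.2.** Let $Q$ be a finite quiver. The torus $\mathsf T$ scales each arrow $a$ with a weight $t_a$ and preserves a potential $\mathsf W$.

A *framing* $\mathbf d$ consists of $Q_0$-graded $\mathsf T$-modules $D_{\rm in},D_{\rm out}$ and a function $\mathsf W_{\mathbf d}$. A framed representation is a representation $\mathcal V$ of $Q$ with graded maps $A\colon D_{\rm in}\to\mathcal V$ and $B\colon\mathcal V\to D_{\rm out}$. The function $\mathsf W_{\mathbf d}$ is a $\mathsf T$-invariant polynomial without constant term in the matrix entries of the maps $B\,p\,A$, where $p$ runs over paths. Framings are added by taking direct sums of the spaces and sums of the functions.

The stack of framed representations of dimension $\mathbf v$ is $\mathfrak M(\mathbf v,\mathbf d)=[R/G]$, where $G=\prod_i GL(\mathbf v_i)$. It carries the function $\mathsf w=\operatorname{tr}\mathsf W+\mathsf W_{\mathbf d}$. We assume that none of the functions $\mathsf w$ that occur has a nonzero critical value. This holds, for example, if they are homogeneous of nonzero degree for some grading of the arrows.

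Put $M^{\mathbf d}_{\mathbf v}=H(\mathfrak M(\mathbf v,\mathbf d),\mathsf w)$, $M^{\mathbf d}=\bigoplus_{\mathbf v}M^{\mathbf d}_{\mathbf v}$, $\mathcal H=M^{\mathbf 0}$ and $\mathcal H_+=\bigoplus_{\alpha\neq0}\mathcal H_\alpha$.

Let $\mathfrak L=[L/P]$ be the stack of exact sequences $0\to E''\to E\to E'\to0$, where $E'$, $E''$, $E$ have framings $\mathbf d'$, $\mathbf d''$, $\mathbf d'+\mathbf d''$. Here $L\subset R$ is the block triangular subspace and $P\subset G$ is a parabolic subgroup. Let $\mathfrak q$ send a sequence to $(E',E'')$ and let $\mathfrak p$ send it to $E$. Then $\mathfrak p$ is proper and $\mathsf w\circ\mathfrak p=(\mathsf w\boxplus\mathsf w)\circ\mathfrak q$.

**Definition 2.3.** The *Hall product* $M^{\mathbf d'}\otimes M^{\mathbf d''}\to M^{\mathbf d'+\mathbf d''}$ is
$$m'\star m''=\mathfrak p_*\mathfrak q^*(m'\boxtimes m'').$$

The left factor corresponds to the quotient. The product is associative [KS, §7], so each $M^{\mathbf d}$ is an $\mathcal H$-bimodule. The virtual normal bundle of $\mathfrak p$ has Euler class
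$$\zeta(E',E'')=\frac{e\Big(\bigoplus_{a\colon i\to j}t_a\operatorname{Hom}(\mathcal V''_i,\mathcal V'_j)\oplus\operatorname{Hom}(D''_{\rm in},\mathcal V')\oplus\operatorname{Hom}(\mathcal V'',D'_{\rm out})\Big)}{e\big(\operatorname{Hom}(\mathcal V'',\mathcal V')\big)},$$
where maps between $Q_0$-graded spaces preserve the grading. This expression is multiplicative in each argument. For zero potential, $\star$ is the shuffle product with kernel $\zeta$.

### 2.3. Stability

Fix $\mathbf v$. Let $\Sigma$ consist of the vectors $0<\alpha\leqslant\mathbf v$ and the unit vectors. We call $\theta\in\mathbb Q^{Q_0}$ *generic* if it does not vanish on any element of $\Sigma$. A framed representation is $\theta$-*stable* if $\theta$ is negative on its nonzero unframed subrepresentations and positive on its nonzero unframed quotients. The stable locus $X=\mathcal M_\theta(\mathbf v,\mathbf d)$ is a smooth variety, projective over the affine quotient $X_0$. The stability condition is called *cyclic* if all $\theta_i<0$, and *cocyclic* if all $\theta_i>0$.

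Write $M=M^{\mathbf d}$ and $V_{\mathbf v}=H(X,\mathsf w)$. The latter is finite dimensional. The following is a form of the results of [Fra, DM].

**Proposition 2.4.** *The restriction $\operatorname{res}\colon M_{\mathbf v}\to V_{\mathbf v}$ is surjective, and its kernel is*
$$\sum_{\theta\cdot\alpha<0}\mathcal H_\alpha\star M_{\mathbf v-\alpha}+\sum_{\theta\cdot\alpha>0}M_{\mathbf v-\alpha}\star\mathcal H_\alpha .\tag{2.2}$$
*Let $s$ be any graded section of $\operatorname{res}$. For the cyclic stability condition, $a\otimes\gamma\mapsto a\star s(\gamma)$ is an isomorphism $\mathcal H\otimes V\to M$. For the cocyclic one, $\gamma\otimes a\mapsto s(\gamma)\star a$ is an isomorphism $V\otimes\mathcal H\to M$.*

*Proof.* Regard the framing as one extra vertex, of dimension $1$ and $\theta$-weight $-\theta\cdot\mathbf v$, and use the slope $\theta/\dim$. Order the Harder–Narasimhan strata $S_0,S_1,\dots$ so that each $U_k=S_0\cup\dots\cup S_k$ is open. Taking graded pieces maps $S_k$ to a product $Z_k$ of stacks of semistable representations. The iterated Hall correspondence of type $k$ has image $\overline{S_k}$, and over $U_k$ it maps isomorphically onto $S_k$ [Rei, §3].

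Vanishing cycles commute with hyperbolic localization [Ric]. As in [COZZ, Prop. 2.4, §4.7.2], this identifies $H(Z_k,\mathsf w)\cong H(S_k,\mathsf w)$ with the critical cohomology of $U_k$ supported on $S_k$. The pushforward to $U_k$, followed by the pullback to $Z_k$, is multiplication by the Euler class of the normal bundle. This is injective, because a central circle acts trivially on $Z_k$ and with nonzero weights on that bundle. We obtain exact sequences
$$0\to H(Z_k,\mathsf w)\to H(U_k,\mathsf w)\to H(U_{k-1},\mathsf w)\to0 .$$
Hence restriction to the semistable locus is surjective, for every framed or unframed dimension vector. We can therefore lift a basis of each $H(Z_k,\mathsf w)$ to the product of the full stacks, and the Hall products of these lifts form a basis of $M_{\mathbf v}$.

On an unstable stratum, the first subrepresentation has positive slope and the last quotient has negative slope. At least one of the two is unframed. So the corresponding basis vectors lie in (2.2). Conversely, all classes in (2.2) are supported on the unstable locus.

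For $\theta=(-1,\dots,-1)$, the Harder–Narasimhan filtration consists of the subrepresentation generated by $D_{\rm in}$, with an arbitrary unframed quotient. This gives the cyclic statement. The cocyclic one follows in the same way from $\theta=(1,\dots,1)$. ∎

## 3. R-matrices

In this section we prove that Hall bimodules multiply, and deduce the Yang–Baxter equation.

### 3.1. Tensor products over the Hall algebra

**Setting 3.1.** Let $\mathbf d_1,\dots,\mathbf d_n$ be framings and let $\mathsf T=\mathsf T_0\times(\mathbb C^*)^n$. The $k$-th circle acts with weight one on both framing spaces of $\mathbf d_k$, and trivially on the arrows of $Q$ and on the other framings. Its equivariant parameter $u_k$ is the *spectral parameter* of $\mathbf d_k$. We write $M_k=M^{\mathbf d_k}$.

**Theorem 3.2.** *The Hall product $M_1\otimes_{\mathcal H}\cdots\otimes_{\mathcal H}M_n\to M^{\mathbf d_1+\dots+\mathbf d_n}$ is an isomorphism of bimodules.*

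*Proof.* By induction it is enough to treat $\mathbf d=\mathbf d'+\mathbf d''$, where a circle $\mathsf A\subset\mathsf T$ scales only $\mathbf d'$. We use the cyclic stability condition. By Proposition 2.4,
$$M'\otimes_{\mathcal H}M''\cong M'\otimes V''\cong\mathcal H\otimes V'\otimes V'',\qquad M\cong\mathcal H\otimes V$$
as left $\mathcal H$-modules. Since $\mathcal H_0=\mathbb K$, a graded map between these free modules is an isomorphism as soon as it is one modulo $\mathcal H_+$. So we must show that
$$V'\otimes V''\to V,\qquad\gamma'\otimes\gamma''\mapsto\operatorname{res}\big(s(\gamma')\star s(\gamma'')\big)\tag{3.1}$$
is bijective. This is the triangularity of Hall envelopes [COZZ, Rmk. 9.5]. We give the argument for arbitrary sections $s$.

The fixed locus $X^{\mathsf A}$ is the union of the products $F_\alpha=\mathcal M_\theta(\mathbf v-\alpha,\mathbf d')\times\mathcal M_\theta(\alpha,\mathbf d'')$. By (2.1), restriction identifies $V$ with $V'\otimes V''$. Let $\gamma''$ have dimension $\mathbf v''$. On the image of $\mathfrak p$, the subrepresentation generated by $D''_{\rm in}$ has dimension at most $\mathbf v''$. Hence (3.1) vanishes on $F_\alpha$ unless $\alpha\leqslant\mathbf v''$.

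Consider the open subset of $X$ on which this dimension is at least $\mathbf v''$. Over it, $E''$ is the subrepresentation generated by $D''_{\rm in}$, so $\mathfrak p$ is a closed embedding. The restriction of (3.1) to $F_{\mathbf v''}$ is therefore $e(N_{\mathfrak p})\cdot\gamma'\boxtimes\gamma''$. The circle $\mathsf A$ acts on $N_{\mathfrak p}$ with weight one, so this Euler class is invertible. Thus (3.1) is triangular with invertible diagonal blocks. ∎

### 3.2. The Yang–Baxter equation

**Definition 3.3.** The *R-matrix* is the composition
$$\check R_{kl}\colon M_k\otimes_{\mathcal H}M_l\xrightarrow{\ \star\ }M^{\mathbf d_k+\mathbf d_l}\xrightarrow{\ \star^{-1}\ }M_l\otimes_{\mathcal H}M_k .$$

It is rational in $u_k,u_l$ and does not depend on a stability condition.

**Theorem 3.4.** *We have $\check R_{lk}\check R_{kl}=1$ and*
$$(\check R_{23}\otimes1)(1\otimes\check R_{13})(\check R_{12}\otimes1)=(1\otimes\check R_{12})(\check R_{13}\otimes1)(1\otimes\check R_{23})\tag{3.2}$$
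*as maps $M_1\otimes_{\mathcal H}M_2\otimes_{\mathcal H}M_3\to M_3\otimes_{\mathcal H}M_2\otimes_{\mathcal H}M_1$.*

*Proof.* The first identity holds by definition. By associativity, each factor in (3.2) commutes with the Hall products to $M^{\mathbf d_1+\mathbf d_2+\mathbf d_3}$. These products are injective by Theorem 3.2. ∎

After a choice of sections, $\check R_{kl}$ is a matrix from $V_k\otimes V_l$ to $V_l\otimes V_k$ with entries in $\mathcal H$. Its reduction modulo $\mathcal H_+$ is the ratio of the two Hall envelopes (3.1). To write the matrix of $1\otimes\check R$, one moves the entries to the left through the first factor, using its right $\mathcal H$-action. This plays the role of the shift of a dynamical parameter. It can turn an entry in $\mathcal H_+$ into a scalar one, which is why (3.2) does not imply a Yang–Baxter equation for Hall envelopes.

**Example 3.5.** We take the cohomological version of the counterexample in [COZZ, Ex. 9.25]. The quiver has one vertex and no arrows. Each $\mathbf d_k$ has one incoming weight $u_k$ and two outgoing weights equal to $u_k+\hbar$. Put
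$$p_k=x-u_k,\qquad q_k=(u_k+\hbar-x)^2 .$$
In dimension one, all our spaces equal $\mathbb K[x]$. Let $|0\rangle,|1\rangle\in M_k$ be the classes $1$ in dimensions zero and one, and let $e=1\in\mathcal H_1$. The Hall product on $M_1\otimes_{\mathcal H}M_2$ sends $|10\rangle$, $|01\rangle$, $e|00\rangle$ to $p_2$, $q_1$, $p_1p_2$. With $u=u_1-u_2$, this gives
$$\begin{aligned}(\hbar-u)^2\,\check R_{12}|10\rangle&=\hbar^2|10\rangle+u\,|01\rangle-u\,e|00\rangle,\\ (\hbar-u)^2\,\check R_{12}|01\rangle&=u(2\hbar^2-u^2)|10\rangle+\hbar^2|01\rangle+u(u-2\hbar)\,e|00\rangle .\end{aligned}$$
The right action on $M_k$ is $|0\rangle\star e=\hbar^2|1\rangle+(x-u_k-2\hbar)\star|0\rangle$.

Set $\hbar=1$ and $v=u_2-u_3$. Consider the coefficient $|100\rangle\to|100\rangle$ in the difference of the two sides of (3.2), multiplied by $(1-u)^2(1-v)^2(1-u-v)^2$. The scalar entries contribute $uv(u+v)(2-v)\neq0$. The entries proportional to $e$ contribute $-u(u+v)+u(u+v)(1-v)^2$, and the two contributions cancel.

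## 4. Quasimaps and qKZ equations

In this section we identify the quantum connection and the shift operators. We fix $\mathbf v$, $\mathbf d$ and a generic $\theta$.

### 4.1. Definitions

A quasimap from a nodal curve is a framed representation $\mathcal E$ in vector bundles, with trivial framing bundles, which is stable away from finitely many smooth unmarked points. Its degree is $\beta=(\deg\mathcal V_i)$.

Let $\mathsf E$ be the set of lattice points in the cone spanned by those vectors of $\pm\Sigma$ on which $\theta$ is negative. We apply [CKM, Lem. 3.2.1] to all stability conditions in the chamber of $\theta$. It shows that $\beta\in\mathsf E$, and that $\beta=0$ only for constant maps. The notation $[\![z]\!]$ refers to series supported on $\mathsf E$.

Let $\mathbb C^*_\epsilon$ rotate $\mathbb P^1$ with weight $\epsilon$ on $T_0\mathbb P^1$. Let $QM^\beta$ be the moduli space of stable quasimaps from $\mathbb P^1$ relative to $\infty$. The domain is $\mathbb P^1$ with a chain of rational curves attached at $\infty$, and a marked point at the end of the chain. This is a Deligne–Mumford stack, proper over $X_0$ [CKM, §7.2], [Oko, §6.4].

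The stack $QM^\beta$ lies over the smooth stack $\mathfrak B$ of such curves with bundles $\mathcal V_i$. It is open in the stack of sections of the bundle $\mathcal R$ of arrows. Its virtual class is defined by the relative obstruction theory $R\pi_*\mathcal R$.

The evaluation $\mathrm{ev}_0$ at $0$ takes values in $\mathfrak M(\mathbf v,\mathbf d)$. The evaluation $\mathrm{ev}_\infty$ at the marked point is a proper map to $X$. Since $\mathsf w$ is constant on a complete connected curve, these maps form a correspondence. The *capped descendent vertex* is
$$\mathsf{Cap}(m)=\sum_\beta z^\beta\,\mathrm{ev}_{\infty*}\big(\mathrm{ev}_0^*m\cap[QM^\beta]^{\rm vir}\big)\in V_{\mathbf v}[\epsilon][\![z]\!],\qquad m\in M_{\mathbf v}.$$
Its constant term is $\operatorname{res}(m)$. We define three more operators in the same way.

- The *two-point operator* $\mathsf Q_\beta\in\operatorname{End}V_{\mathbf v}$ is given by the space $Q_{0,2}(X,\beta)$ of unparametrized two-pointed genus zero stable quasimaps. The *quantum connection* is
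$$\epsilon z_i\partial_{z_i}+\mathsf C_i,\qquad\mathsf C_i=c_1(\mathcal V_i)+\sum_{\beta\ne0}\beta_i\,z^\beta\,\mathsf Q_\beta .$$
- For a tautological class $f\in H_G(\mathrm{pt})\otimes\mathbb K$, the *quantum multiplication* $\widehat f$ is given by quasimaps from $\mathbb P^1$ relative to $0$ and $\infty$, with $f(\mathcal V|_1)$ inserted and $\epsilon=0$.
- In Setting 3.1, let $\mathbf d=\sum\mathbf d_k$. The *shift operator* $\mathsf S_k$ is given by quasimaps relative to $0$ and $\infty$ for which the framing bundles of $\mathbf d_k$ are tensored with $\mathcal O([0])$.

We write $QM^+$ and $\mathsf{Cap}^+$ for the versions of $QM$ and $\mathsf{Cap}$ with the same twist as in $\mathsf S_k$. The fibre of $\mathcal O([0])$ has weight $\epsilon$ at $0$ and weight zero at $\infty$. So $\mathsf S_k$ and $\mathsf{Cap}^+$ are semilinear for
$$\sigma_k\colon u_k\mapsto u_k+\epsilon .$$
In the twisted case $\mathrm{ev}_\infty$ is proper on the fixed locus of the $k$-th circle, and we push forward by localization. The coefficients are then taken in $\mathbb K(\epsilon)$, and the monomials in $z$ are inverted.

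We use two standard identities between virtual classes. They concern the smooth variety $X$ and do not involve the potential. By Lemma 2.1 they give identities between operators on critical cohomology.

*Localization* ([GP], [CK, §4], [Oko, §7]). The $\mathbb C^*_\epsilon$-fixed locus of $QM$ consists of the fixed quasimaps $F$ with domain $\mathbb P^1$, and the products $F\times_XQ_{0,2}(X,\beta)$. On the latter, smoothing the node contributes the factor $(-\epsilon-\psi)^{-1}$. If $\mathsf{Ver}$ denotes the contribution of $F$, then
$$\mathsf{Cap}=\Psi\circ\mathsf{Ver},\qquad\Psi=1-\epsilon^{-1}\sum_{\beta\neq0}z^\beta\mathsf Q_\beta+O(\epsilon^{-2}).\tag{4.1}$$

*Degeneration* ([LW], [Oko, §6.5]). Degenerate $\mathbb P^1$ to a union $C_0\cup C_\infty$, with $0\in C_0$ and $\infty\in C_\infty$. The virtual class specializes to the refined product, over $X$, of the virtual classes of the two components relative to the node. Placing the twist, or the insertion $f$, on $C_\infty$ gives
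$$\mathsf{Cap}^+=\mathsf S_k\circ\mathsf{Cap},\qquad\quad\mathsf{Cap}(f\cdot m)=\widehat f\,\mathsf{Cap}(m)\quad\text{at }\epsilon=0.\tag{4.2}$$
For the second identity we used that $f(\mathcal V|_0)=f(\mathcal V|_1)$ when $\epsilon=0$.

### 4.2. Hecke modifications

Let $\tau$ be the pullback under $E\mapsto E\otimes T_0\mathbb P^1$. On $\mathcal H[\epsilon]$ it is a $\mathbb K[\epsilon]$-linear automorphism which adds $\epsilon$ to all Chern roots. On $M_k$ it also twists the framing, so it is $\sigma_k$-semilinear, and we denote it by $\tau_k$. On the groups $M^{\mathbf d''}$ whose framing does not contain $\mathbf d_k$, the automorphism $\sigma_k$ acts through the coefficients.

**Proposition 4.1.**

(a) *For $a\in\mathcal H_\alpha$ and $m\in M^{\mathbf d}_{\mathbf v-\alpha}$,*
$$\mathsf{Cap}(a\star m)=z^\alpha\,\mathsf{Cap}\big(m\star\tau(a)\big).$$

(b) *Let $\mathbf d=\mathbf d_k+\mathbf d''$. For $m'\in(M_k)_\alpha$ and $m''\in M^{\mathbf d''}_{\mathbf v-\alpha}$,*
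$$\mathsf{Cap}^+(m'\star m'')=z^\alpha\,\mathsf{Cap}\big(\sigma_k(m'')\star\tau_k(m')\big).$$

*Proof.* We treat both cases together. Let $\mathbf d'=\mathbf d_k$ in (b). In (a), let $\mathbf d'=\mathbf 0$, so that $QM^+=QM$. Let $\mathfrak L$ be the stack of extensions whose quotient has dimension $\alpha$ and framing $\mathbf d'$. Let $\mathfrak L^{\rm op}$ be the stack of extensions in the opposite order. By Lemma 2.1, the two sides are computed on
$$Z^+=QM^{+,\beta}\times_{\mathfrak M}\mathfrak L,\qquad Z=QM^{\beta-\alpha}\times_{\mathfrak M}\mathfrak L^{\rm op},$$
with the refined Gysin pullbacks of the virtual classes. We identify these spaces, their classes, and their maps.

**The spaces.** A point of $Z^+$ is a twisted quasimap $\mathcal E^+$ with a quotient representation $\mathcal E^+|_0\to E'$. Put
$$\mathcal E=\ker(\mathcal E^+\to E').$$
This is a representation in vector bundles of degree $\beta-\alpha$. Its framing bundles are trivial, because the modification turns $D'\otimes\mathcal O([0])$ into $D'\otimes\mathcal O$. It agrees with $\mathcal E^+$ away from $0$, so it is a stable quasimap. Its fibre at $0$ contains the subrepresentation $\mathcal E^+(-[0])/\mathcal E(-[0])$, and this subrepresentation determines $\mathcal E^+$.

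To do this in families, let $\widetilde{\mathfrak B}$ be the stack of curves with pairs of graded bundles
$$\mathcal V^+(-[0])\subset\mathcal V\subset\mathcal V^+,\qquad\dim\mathcal V^+/\mathcal V=\alpha .$$
Both of its projections to $\mathfrak B$ are Grassmann bundles. The bundles of arrows $\mathcal R^+$ and $\mathcal R$ agree away from $0$, and $\widetilde{\mathcal R}=\mathcal R^+\cap\mathcal R$ consists of the arrows that preserve both lattices.

Choose a local coordinate $y$ at $0$ and local splittings $\mathcal E^+=\mathcal E'\oplus\mathcal E''$ and $\mathcal E=y\mathcal E'\oplus\mathcal E''$ of the underlying bundles. An arrow of $\mathcal E^+$ preserves $\mathcal E$ if and only if its block $\mathcal E''\to\mathcal E'$ vanishes at $0$. An arrow of $\mathcal E$ preserves $\mathcal E^+$ if and only if its block $y\mathcal E'\to\mathcal E''$ vanishes at $0$. So $\widetilde{\mathcal R}$ is a vector bundle, and there are exact sequences
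$$0\to\widetilde{\mathcal R}\to\mathcal R^+\to(R/L)_0\to0,\qquad0\to\widetilde{\mathcal R}\to\mathcal R\to(R/L^{\rm op})_0\to0,\tag{4.3}$$
whose last terms are vector bundles on $\widetilde{\mathfrak B}$ placed at the point $0$. Hence $Z^+$ and $Z$ are the same open substack of the stack of sections of $\widetilde{\mathcal R}$ over $\widetilde{\mathfrak B}$.

**The classes.** Factor $\mathfrak p$ as $[L/P]\to[R/P]\to[R/G]$. The base change of $QM^+$ along the second map is $QM^+\times_{\mathfrak B}\widetilde{\mathfrak B}$, and its virtual class is the flat pullback. The first map imposes the vanishing of a section of $R/L$. By the first sequence in (4.3) and the functoriality of virtual pullbacks [Man, Thm. 4.8], the class $\mathfrak p^![QM^+]^{\rm vir}$ is the virtual class of the obstruction theory $R\pi_*\widetilde{\mathcal R}$ over $\widetilde{\mathfrak B}$. The second sequence gives the same description of the class on $Z$.

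**The maps.** The two maps $\mathrm{ev}_\infty$ agree. The fibre $\mathcal E^+|_0$ has quotient $E'$ and subrepresentation $E''=\mathcal E/\mathcal E^+(-[0])$. The fibre $\mathcal E|_0$ has quotient $E''$ and subrepresentation $E'\otimes T_0^*\mathbb P^1$. So the two maps to the product of stacks differ by exchanging the factors and twisting $E'$, together with its framing, by $T_0\mathbb P^1$. This gives the operators $\tau$, $\tau_k$ and $\sigma_k$ in the statement. The difference of the degrees gives $z^\alpha$. ∎

### 4.3. The quantum connection

**Definition 4.2.** The *twisted trace* $\operatorname{Tr}(M)_{\mathbf v}$ is the quotient of $M_{\mathbf v}[\epsilon][\![z]\!]$ by the closed $\mathbb K[\epsilon][\![z]\!]$-submodule generated by
$$a\star m-z^\alpha\,m\star\tau(a)\quad(\theta\cdot\alpha<0),\qquad z^{-\alpha}a\star m-m\star\tau(a)\quad(\theta\cdot\alpha>0),$$
for $a\in\mathcal H_\alpha$ and $m\in M_{\mathbf v-\alpha}$.

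Write $c_i=c_1(\mathcal V_i)$. Multiplication by $c_i$ is a derivation of $\star$, and $\tau(c_ia)=(c_i+\epsilon\alpha_i)\tau(a)$. Hence $\nabla_i=\epsilon z_i\partial_{z_i}+c_i$ acts on $\operatorname{Tr}(M)_{\mathbf v}$.

**Theorem 4.3.** *The capped vertex induces an isomorphism $\operatorname{Tr}(M)_{\mathbf v}\to V_{\mathbf v}[\epsilon][\![z]\!]$, and*
$$\mathsf{Cap}\circ\nabla_i=(\epsilon z_i\partial_{z_i}+\mathsf C_i)\circ\mathsf{Cap}.$$
*It is also an isomorphism with coefficients in $\mathbb K(\epsilon)$, and at $\epsilon=0$.*

*Proof.* By Proposition 4.1(a), $\mathsf{Cap}$ descends to the twisted trace. Choose a section $s$ of $\operatorname{res}$. By Proposition 2.4, $m-s(\operatorname{res}m)$ is the constant term of a sum of relations. So there is a linear map $\Theta\colon M_{\mathbf v}\to M_{\mathbf v}[\epsilon][\![z]\!]$, without constant term in $z$, such that $m\equiv s(\operatorname{res}m)+\Theta(m)$ in the twisted trace. Iterating, we get
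$$m\equiv s\circ\operatorname{res}\circ(1-\Theta)^{-1}(m).\tag{4.4}$$
Thus $s\colon V_{\mathbf v}[\epsilon][\![z]\!]\to\operatorname{Tr}(M)_{\mathbf v}$ is surjective. The composition $\mathsf{Cap}\circ s$ has constant term $1$, so it is invertible. Therefore both maps are isomorphisms. The same argument works over $\mathbb K(\epsilon)$ and at $\epsilon=0$.

For a quasimap of degree $\beta$ with domain $\mathbb P^1$, we have $\mathrm{ev}_0^*c_i=\mathrm{ev}_\infty^*c_i+\epsilon\beta_i$. Hence $\mathsf{Ver}$ commutes with $\epsilon z_i\partial_{z_i}+c_i$. By (4.1),
$$\mathsf{Cap}\circ\nabla_i=(\epsilon z_i\partial_{z_i}+\mathsf C_i')\circ\mathsf{Cap},\qquad\mathsf C'_i=\Psi c_i\Psi^{-1}-\epsilon\,(z_i\partial_{z_i}\Psi)\Psi^{-1}=\mathsf C_i+O(\epsilon^{-1}).$$
Since $\mathsf{Cap}$ maps onto $V_{\mathbf v}[\epsilon][\![z]\!]$, the coefficients of $\mathsf C'_i$ are polynomial in $\epsilon$. So $\mathsf C_i'=\mathsf C_i$. ∎

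**Corollary 4.4.** *The operators $\mathsf{Cap}$ and $\mathsf Q_\beta$ are determined by the bimodule $M$, the automorphism $\tau$ and the classes $c_i$.*

*Proof.* By (4.4), the matrix of $\nabla_i$ in the frame $s$ is $A_i=\operatorname{res}\circ(1-\Theta)^{-1}\circ c_i\circ s$. The series $g=\mathsf{Cap}\circ s=1+\sum_{\beta\ne0}g_\beta z^\beta$ satisfies
$$\epsilon z_i\partial_{z_i}g+\mathsf C_i\,g=gA_i .$$
Choose $i$ with $\beta_i\neq0$. The coefficient of $z^\beta$ expresses
$$(\epsilon\beta_i+\operatorname{ad}c_i)\,g_\beta+\beta_i\mathsf Q_\beta$$
through $A_i$ and terms of lower degree. Here $g_\beta$ is polynomial in $\epsilon$ and $\mathsf Q_\beta$ is independent of $\epsilon$. Division with remainder by $\epsilon\beta_i+\operatorname{ad}c_i$ determines both. ∎

### 4.4. Shift operators

We work in Setting 3.1, over $\mathbb K(\epsilon)$ and with the monomials in $z$ inverted. Theorem 3.2 identifies $\operatorname{Tr}(M^{\mathbf d})$ with $\operatorname{Tr}(M_1\otimes_{\mathcal H}\cdots\otimes_{\mathcal H}M_n)$, for any order of the factors. When $M_k$ is the first factor, define the *rotation*
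$$\rho_k(m'\otimes m'')=z^{\alpha}\,\sigma_k(m'')\otimes\tau_k(m'),\qquad m'\in(M_k)_\alpha,$$
where $m''$ lies in the product of the other factors. It exchanges the relation $m'\star a\otimes m''=m'\otimes a\star m''$ with the relation of Definition 4.2, so it is well defined on twisted traces. The *qKZ operator* is
$$\mathsf K_k=\check R_{k+1,k}\cdots\check R_{n,k}\circ\rho_k\circ\check R_{1,k}\cdots\check R_{k-1,k},$$
where each R-matrix acts on two adjacent factors. It moves $M_k$ to the front, rotates it to the back, and returns it to its place.

**Theorem 4.5.** *We have $\mathsf S_k\circ\mathsf{Cap}=\mathsf{Cap}\circ\mathsf K_k$.*

*Proof.* The R-matrices do not change the image of a tensor in $M^{\mathbf d}$. So, as an operator on $\operatorname{Tr}(M^{\mathbf d})$,
$$\mathsf K_k(m'\star m'')=z^\alpha\,\sigma_k(m'')\star\tau_k(m'),\qquad m'\in(M_k)_\alpha .$$
By (4.2) and Proposition 4.1(b),
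$$\mathsf S_k\,\mathsf{Cap}(m'\star m'')=\mathsf{Cap}^+(m'\star m'')=\mathsf{Cap}\,\mathsf K_k(m'\star m'').$$
These products span $M^{\mathbf d}$ by Theorem 3.2. ∎

## 5. Transfer matrices and Bethe equations

In this section, $\theta$ is cyclic and $\epsilon=0$. We identify the transfer matrices with operators of quantum multiplication and describe their spectrum.

### 5.1. Definitions

Let $\mathbf a$ be an auxiliary framing. Enlarge $\mathsf T$ by a circle that scales only $\mathbf a$, with parameter $u$. We keep the notation $\mathcal H$, $M=M^{\mathbf d}$ and $N=M^{\mathbf a}$ for the groups over the original field $\mathbb K$. We let the new circle act with weight one on the gauge spaces of $\mathfrak M(\gamma,\mathbf a)$ as well. It then acts trivially on that stack, whose critical cohomology becomes $N\otimes\mathbb K(u)$.

Let $U=N/N\star\mathcal H_+$. By Proposition 2.4, this is the critical cohomology of the *cocyclic* quiver varieties with framing $\mathbf a$. Choose $n_k\in N$, of dimensions $\gamma_k$, which lift a basis $\bar n_k$ of $U$. By Proposition 2.4 and Theorem 3.2, there are unique operators $L_{lk}(u)$ on $M\otimes\mathbb K(u)$ such that
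$$m\star n_k=\sum_ln_l\star L_{lk}(u)(m).\tag{5.1}$$
They are the matrix coefficients of $\check R\colon M\otimes_{\mathcal H}N\to N\otimes_{\mathcal H}M$ in the auxiliary factor. The *transfer matrix* is the supertrace
$$T_{\mathbf a}(u)=\sum_kz^{\gamma_k}L_{kk}(u).$$

Let $E$ and $F$ be the universal representations with framings $\mathbf d$ and $\mathbf a$. The $q$-*character* of $\mathbf a$ is
$$\chi_{\mathbf a}(u)=\sum_\gamma z^\gamma\operatorname{str}_{U_\gamma}\frac{\zeta(E,F)}{\zeta(F,E)} .$$
We expand it at $u=\infty$. Its coefficients are tautological classes of $E$.

### 5.2. Restriction of Hall products

Let $j\colon(E_0,E_1)\mapsto E_0\oplus E_1$ be the direct sum map, where the new circle acts on $E_0$ with weight one and on $E_1$ trivially. The framing of $E_0$ is $\mathbf a$ or zero, and the framing of $E_1$ is $\mathbf d$ or zero. Put
$$\Delta=\zeta(E_0,E_1)^{-1}j^*,$$
summed over all splittings of the dimension vector and expanded at $u=\infty$. The next lemma is a framed form of the bialgebra property of [Dav, JKL].

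**Lemma 5.1.** *For a Hall product with quotient $E'$ and subrepresentation $E''$,*
$$\Delta(m'\star m'')=(\star\otimes\star)\left(\frac{\zeta(E'_1,E''_0)}{\zeta(E''_0,E'_1)}\cdot\Delta m'\otimes\Delta m''\right),$$
*where the first product combines $E'_0$ with $E''_0$, and the second combines $E'_1$ with $E''_1$.*

*Proof.* The map $\mathfrak p$ is represented by the proper map $G\times^PL\to R$. Restrict the equivariance to the Levi subgroup of $E_0\oplus E_1$, and apply (2.1) on $G\times^PL$ for the new circle. All the Euler classes involved are invertible as series in $u^{-1}$.

The fixed components are the products of the Hall correspondences for $E_0$ and $E_1$. On such a component, $\mathfrak q^*(m'\boxtimes m'')$ restricts to the pullback of $j^*m'\boxtimes j^*m''$. The moving part of the virtual normal bundle of $\mathfrak p$ has Euler class $\zeta(E'_0,E''_1)\zeta(E'_1,E''_0)$. Hence
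$$j^*(m'\star m'')=(\star\otimes\star)\big(\zeta(E'_0,E''_1)\,\zeta(E'_1,E''_0)\cdot j^*m'\otimes j^*m''\big).$$
It remains to divide by $\zeta(E_0,E_1)=\zeta(E'_0,E'_1)\,\zeta(E''_0,E''_1)\,\zeta(E'_0,E''_1)\,\zeta(E''_0,E'_1)$. ∎

### 5.3. The $q$-character formula

**Theorem 5.2.** *As series in $z$ and $u^{-1}$,*
$$\mathsf{Cap}\circ T_{\mathbf a}(u)=\widehat{\chi_{\mathbf a}(u)}\circ\mathsf{Cap}.$$
*In particular, the transfer matrices descend to commuting operators on $\operatorname{Tr}(M)|_{\epsilon=0}$.*

*Proof.* We conjugate $L$ to a triangular matrix by a matrix with entries in $\mathcal H$. Let $\bar\Delta$ be $\Delta$ followed by the projection $N\to U$ in the first factor. Write
$$\bar\Delta(n_k)=\sum_l\bar n_l\otimes h_{lk},\qquad h_{lk}\in\mathcal H_{\gamma_k-\gamma_l}(\!(u^{-1})\!).$$
If $\gamma_l=\gamma_k$, then $h_{lk}=\delta_{lk}$. So the matrix $h$ is unitriangular and has an inverse of the same shape.

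Apply Lemma 5.1 to $n_k\star m$. The terms with $E''_0\neq0$ have first factor in $N\star\mathcal H_+$. The remaining terms give
$$\bar\Delta(n_k\star m)=\sum_l\bar n_l\otimes h_{lk}\star m .\tag{5.2}$$

Now apply the lemma to $m\star n_k$. The kernel of $N\to U$ is stable under left multiplication by $\mathcal H$ and under tautological classes. So we may replace $\Delta n_k$ by $\sum_ln_l\otimes h_{lk}$. The factor in the lemma does not involve $E''_1$. Therefore
$$\bar\Delta(m\star n_k)=\sum_{j,l}\bar n_j\otimes\widetilde L_{jl}(m)\star h_{lk},\tag{5.3}$$
where $\sum_j\bar n_j\otimes\widetilde L_{jl}(m)$ is obtained from $\Delta m\otimes\bar n_l$ by multiplying by that factor and letting the first component of $\Delta m$ act on $U$.

This action raises the dimension by $\dim E'_0$. So $\widetilde L_{jl}=0$ unless $\gamma_j\geqslant\gamma_l$, and the blocks with $\gamma_j=\gamma_l$ come from the term $1\otimes m$ of $\Delta m$. These blocks are multiplication by $\zeta(E,F)/\zeta(F,E)$. Hence
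$$\sum_jz^{\gamma_j}\widetilde L_{jj}(m)=\chi_{\mathbf a}(u)\cdot m .\tag{5.4}$$

Applying $\bar\Delta$ to (5.1) and using (5.2) and (5.3), we obtain the matrix identity
$$L(m)=h^{-1}\star\widetilde L(m)\star h .$$
The entry $(h^{-1})_{kj}$ has dimension $\gamma_j-\gamma_k$. By Proposition 4.1(a),
$$\begin{aligned}\mathsf{Cap}\big(T_{\mathbf a}(u)m\big)&=\sum_{j,k,l}z^{\gamma_k}\,\mathsf{Cap}\big((h^{-1})_{kj}\star\widetilde L_{jl}(m)\star h_{lk}\big)\\&=\sum_{j,k,l}z^{\gamma_j}\,\mathsf{Cap}\big(\widetilde L_{jl}(m)\star h_{lk}\star(h^{-1})_{kj}\big)=\sum_jz^{\gamma_j}\,\mathsf{Cap}\big(\widetilde L_{jj}(m)\big).\end{aligned}$$
Only indices with $\gamma_l\leqslant\gamma_k\leqslant\gamma_j$ occur, and each term is divisible by $z^{\gamma_j}$. So the sums are finite in each degree in $z$. The theorem now follows from (5.4) and (4.2). ∎

Suppose that $\mathbf a$ consists of one incoming line at the vertex $i$. Then $U=\mathbb K$ and $\chi_{\mathbf a}(u)=\prod_l(x_{il}-u)$, where $x_{il}$ are the Chern roots of $\mathcal V_i$. This is Baxter's $Q$-operator. So the coefficients of the transfer matrices generate, over $\mathbb K[\![z]\!]$, the whole algebra of quantum multiplication by tautological classes.

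### 5.4. The spectrum

By (4.2) and Theorem 4.3, $f\mapsto\widehat f$ is a ring homomorphism. A joint eigenvalue is therefore given by evaluation at a collection of roots $x_{il}$ in an algebraic closure of $\operatorname{Frac}\mathbb K[\![z]\!]$. Put
$$P_i^{\rm in}(x)=\prod_{b}(x-b),\qquad P_i^{\rm out}(x)=\prod_{b'}(b'-x),$$
where $b$ runs over the weights of $D_{{\rm in},i}$ and $b'$ over the weights of $D_{{\rm out},i}$.

**Corollary 5.3.** *The roots $x_{il}$ of a joint eigenvalue are algebraic over $\mathbb K(z)$. Each root $x=x_{ik}$ satisfies the Bethe equation*
$$P^{\rm in}_i(x)\prod_{a\colon j\to i}\ {\prod_l}'(x-x_{jl}+t_a)=(-1)^{\mathbf v_i-1}z_i\,P_i^{\rm out}(x)\prod_{a\colon i\to j}\ {\prod_l}'(x_{jl}-x+t_a),$$
*where the prime omits $(j,l)=(i,k)$.*

*Proof.* Let $\alpha$ be the $i$-th unit vector and let $j$ be the direct sum map on $\mathfrak M(\alpha,\mathbf 0)\times\mathfrak M(\mathbf v-\alpha,\mathbf d)$. For $m\in M_{\mathbf v}$, and for either order of the extension, $\mathfrak p^*m=\mathfrak q^*j^*m$. This holds because $\mathfrak q^*$ is an isomorphism whose inverse is the restriction to split extensions.

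Let $g(x)$ be a polynomial in the Chern root of the first factor, and apply Proposition 4.1(a) to $g(x)\,j^*m$. By the projection formula, the tautological class
$$\sum_k\frac{g(x_{ik})\,\Phi(x_{ik})}{\prod_{l\neq k}(x_{ik}-x_{il})}$$
acts by zero. Here $\Phi$ is the difference of the two sides of the Bethe equation, written as a polynomial in $x$ with symmetric coefficients. The sum is the total residue of $g\,\Phi/\prod_l(x-x_{il})$. Evaluate at the eigenvalue, extend scalars, and take $g=\prod_{l\ne k}(x-x_{il})$. This gives $\Phi(x_{ik})=0$.

For algebraicity, let $C$ be the quotient of $M_{\mathbf v}[z]$ by the relations of Definition 4.2 at $\epsilon=0$, without completion. These relations are stable under tautological classes. So $C$ is a finitely generated module over $\mathcal A=H_G(\mathrm{pt})\otimes\mathbb K[z]$, and $C/(z)C=V_{\mathbf v}$ is finite dimensional.

It follows that the components of $\operatorname{Supp}C$ which meet $\{z=0\}$ have dimension at most $|Q_0|$. For a tautological class $f$, some nonzero polynomial $r(z,f)$ therefore vanishes on them. Some $b\in1+(z)\mathcal A$ vanishes on the other components. A power of $b\cdot r(z,f)$ annihilates $C$, and hence also $V_{\mathbf v}[\![z]\!]$, on which $b$ acts invertibly. So $r(z,\widehat f)$ is nilpotent. ∎

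**Example 5.4.** Take $n\geqslant2$ framings as in Example 3.5, and $\mathbf v=1$. Then $X$ is the total space of $\mathcal O(-1)^{\oplus2n}$ over $\mathbb P^{n-1}$. With $p=\prod_kp_k$ and $q=\prod_kq_k$,
$$\operatorname{Tr}(M)_1\big|_{\epsilon=0}=\mathbb K[x][\![z]\!]/(p-zq),$$
which has rank $n$. The polynomial $p-zq$ has degree $2n$ in $x$. It is irreducible over $\mathbb K(z)$, because it is linear in $z$ with coprime coefficients.

By Theorem 4.5, $\mathsf S_1$ specializes at $\epsilon=0$ to multiplication by $y=p_1/q_1$. This is a rational function of degree two in $x$, and its deck involution exchanges $x=u_1$ and $x=\infty$. The function $z=p/q$ vanishes at these points to orders $1$ and $n$, so it is not invariant. Hence $\mathbb K(y,z)=\mathbb K(x)$.

Thus $\widehat{c_1}$ and $\mathsf S_1|_{\epsilon=0}$ are $n\times n$ matrices whose eigenvalues have degree $2n$ over $\mathbb K(z)$. Neither is conjugate to a matrix that is rational in $z$. This rules out a rational Casimir formula. It also rules out a qKZ description with scalar R-matrices, in any frame that is regular and invertible at $\epsilon=0$.

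## 6. The case of symmetric quivers

In this section $Q$ is symmetric, and we compare our R-matrices with critical stable envelopes.

We use the following result [COZZ, Thms. 1.2, 1.3]. Suppose that two framings are symmetric and $\theta$ is generic, or that they are antidominant and $\theta$ is cyclic. Then the closure of the diagonal of the stable locus defines a section $\mathbf\Psi$ of $\operatorname{res}$, and
$$\mathbf\Psi(\gamma')\star\mathbf\Psi(\gamma'')=\mathbf\Psi\big(\mathrm{HallEnv}(\gamma'\otimes\gamma'')\big).\tag{6.1}$$
For symmetric framings, $\mathrm{HallEnv}$ is the stable envelope.

**Proposition 6.1.** *Let all $\mathbf d_k$ be antidominant and let $\theta$ be cyclic. In the frame $s=\mathbf\Psi$, the matrix $\check R_{kl}$ has scalar entries and is the ratio of the Hall envelopes for the two chambers. In the frame $\mathsf{Cap}(\mathbf\Psi\gamma_1\star\dots\star\mathbf\Psi\gamma_n)$, the shift operators are the ordinary qKZ operators of these R-matrices.*

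*Proof.* By (6.1), the Hall product in either order maps $\mathbf\Psi(V_k)\otimes\mathbf\Psi(V_l)$ onto the image of $\mathbf\Psi$. This gives the first claim. Since $\mathbf\Psi$ is defined by an equivariant correspondence, it commutes with $\tau_k$ and $\sigma_k$. So $\rho_k$ acts on the product of the spaces $\mathbf\Psi(V_l)$ by the cyclic permutation, the factor $z^\alpha$, and the shift of $u_k$. The second claim now follows from Theorem 4.5. ∎

Now let $\mathbf d$ have any shift. Let $\mathbf a_1,\mathbf a_2$ be symmetric auxiliary framings with independent spectral parameters, and choose the lifts $n_k$ in (5.1) by means of $\mathbf\Psi$. Write $L_r\colon M\otimes U_r\to U_r\otimes M$ for the operators (5.1). Let $\check R\colon U_1\otimes U_2\to U_2\otimes U_1$ be the ordinary stable envelope R-matrix.

**Proposition 6.2.** *The operators $L_r$ satisfy the RTT relation*
$$(\check R\otimes1)(1\otimes L_2)(L_1\otimes1)=(1\otimes L_1)(L_2\otimes1)(1\otimes\check R)$$
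*as maps $M\otimes U_1\otimes U_2\to U_2\otimes U_1\otimes M$, with all tensor products taken over the ground field.*

*Proof.* By (5.1) and (6.1), each factor commutes with the Hall products to $M^{\mathbf a_1+\mathbf a_2+\mathbf d}$. The Hall product is injective on $U_2\otimes U_1\otimes M$ by Proposition 2.4 and Theorem 3.2. ∎

So for every shift, $M^{\mathbf d}$ is a module over the RTT algebra of the critical stable envelope R-matrices, and the $T_{\mathbf a}(u)$ are its transfer matrices in the usual sense. By Theorems 4.3 and 5.2, the quantum cohomology of $(X,\mathsf w)$ is the quotient of $M^{\mathbf d}_{\mathbf v}[\![z]\!]$ by twisted Hall commutators, as a module over these transfer matrices.
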